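\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title{Lagrangian tori and symplectomorphic algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $abc$--surfaces of Catanese and Wajnryb, with their canonical
symplectic forms, are classified up to symplectomorphism by their Chern numbers.
This settles the question of their symplectic equivalence, and it gives
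arbitrarily large families of simply connected surfaces of general type which
are canonically symplectomorphic but not deformation equivalent. The surfaces
differ by surgeries on Lagrangian tori with vanishing cycles, and we undo these
surgeries without leaving the canonical cohomology class. The same method shows
that holomorphic Lefschetz fibrations with full monodromy and equal numerical
invariants become canonically symplectomorphic after a base change.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Our subject is the extent to which the symplectic structure of an algebraic
surface remembers the deformation type of its complex structure. If the
canonical class $K$ of a surface is ample, then the K\"ahler forms in the class
$K$ are all isotopic, by Moser's theorem. We call any of them the
\emph{canonical form}, and we say that two surfaces are \emph{canonically
symplectomorphic} if their canonical forms are symplectomorphic. Catanese
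\cite{C3} extended this notion to all minimal surfaces of general type and
showed that it is invariant under deformation. He also showed that Manetti's
examples \cite{Man} of diffeomorphic surfaces which are not deformation
equivalent are canonically symplectomorphic. Those surfaces are not simply
connected.

Simply connected surfaces which are diffeomorphic but not deformation equivalent
were found by Catanese and Wajnryb \cite{CW}. They are the
\emph{$abc$--surfaces}
\[ S(a,b,c)\colon\qquad z^2=P(t,x),\qquad w^2=Q(t,x), \]
where $P$ and $Q$ define smooth transverse curves of bidegrees $(2a,2b)$ and
$(2c,2b)$ in $\PP^1\times\PP^1$. It is proved in \cite{CW} that $S(a,b,c)$ is
diffeomorphic to $S(a+1,b,c-1)$ when $a,b,c-1\ge2$. Whether they are canonically
symplectomorphic was left open; see \cite{C2}. Catanese, L\"onne and Wajnryb
\cite{CLW} later distinguished the surfaces by the braid monodromy of their
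projections to $\PP^1\times\PP^1$, and they regarded this as a hint that the
answer might be negative. That would have given a closed $4$--manifold with two
cohomologous symplectic forms which are not symplectomorphic.

The difficulty lies in the cohomology class. The diffeomorphism of \cite{CW} is
an isomorphism of Lefschetz fibrations, so the two canonical forms are joined by
a path of symplectic forms \cite{G2,Th}. But this path adds a large multiple of
the fiber class to $K$. The known general way of converting such a path into an
isotopy \cite{McD} needs a supply of holomorphic curves which is not available
when $b^+>1$.

Our approach has parallels with the work of Fintushel and Stern \cite{FS} on the
Lagrangian tori $T_\gamma=S^1\times\gamma$, where $\gamma$ is a loop on the
fiber of a fibered $3$--manifold. They exploit three facts. Surgery on
$T_\gamma$ in the Lagrangian framing composes the monodromy with a Dehn twist.
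The symplectic and the homological normalizations of $T_\gamma$ differ by a
computable defect. A surgery in the direction of a vanishing cycle contributes
nothing to their invariants. Fintushel and Stern use the defect to tell tori
apart, whereas we shall use an analogous quantity to prove that manifolds are
the same. Our tori
lie in the neck of a fiber sum, and our defect is a real number which compares
symplectic area with the canonical class. It can be cancelled inside the neck at
no cost in volume. Once it is cancelled, surgery along a vanishing cycle does
not change the symplectomorphism type.

The outcome for $abc$--surfaces is as follows.

\begin{thm}\label{T1}
{\rm(a)} Two $abc$--surfaces with parameters in the range $a,c\ge1$, $a+c\ge3$,
$b\ge2$ are canonically symplectomorphic if and only if they have the same Chern
numbers. In particular, the symplectomorphism type of $S(a,b,c)$ depends only on
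$b$ and $a+c$.

\noindent{\rm(b)} For every $h$ there are $h$ simply connected surfaces with
ample canonical class which are canonically symplectomorphic, and no two of
which are deformation equivalent.
\end{thm}

As far as we know, part (b) gives the first simply connected examples of this
kind. In Section~\ref{BC} we show that the phenomenon is not special to
$abc$--surfaces: after a base change of high degree, the canonical form of a
fibered surface with full monodromy is determined by numerical invariants
(Theorem~\ref{T2}).

\section{Symplectic forms on Lefschetz fibrations}\label{Forms}

Fix a closed oriented surface $F$ of genus $g\ge2$ and an area form $\omega_F$
of total area $2g-2$. Write $\Mod(F)$ for its mapping class group. Cohomology
will have real coefficients.

A \emph{Lefschetz fibration} $f\colon X\to S^2$ with fiber $F$ comes with
orientation-preserving complex charts about each critical point and its image,
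in which $f=z_1^2+z_2^2$. We allow several critical points on one fiber. Let$\vp\in H^2(X)$ be the Poincar\'e dual of a fiber. Let $e\in H^2(X)$ be the Euler
class of the dual of $\ker df$; this class is defined away from the critical
points and extends uniquely over them. Set
\[ K=e-2\vp. \]
When $f$ is holomorphic, $K$ is the canonical class and $e$ is the relative
canonical class. Note that $e\cdot\vp=2g-2$, so $\vp\ne0$.

\begin{defn}\label{block}
A closed $2$--form $\tau$ on $X$ is \emph{positive} if
\begin{enumerate}
\item[(i)] it is positive on $\ker df$ at each regular point,
\item[(ii)] it tames the complex structure at each critical point, and
\item[(iii)] $\tau\wedge\tau\ge0$ everywhere.
\end{enumerate}
A \emph{block} $\bX=(X,f,\tau,j)$ consists of a Lefschetz fibration, a positive
form with $[\tau]=e-\nu\vp$ for some $\nu\in\R$, and a \emph{marking} $j$, that
is, an orientation-preserving diffeomorphism from $F$ to a regular fiber. We call
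$\nu=\nu(\bX)$ the \emph{surplus}. Two blocks are \emph{equivalent},
$\bX\sim\bX'$, if they are joined by a finite chain of isomorphisms and of smooth
one-parameter families of blocks of constant surplus.
\end{defn}

Isotopic markings give equivalent blocks. Thus for $\psi\in\Mod(F)$ we may write
$\bX\psi$ for the block with marking $j\circ\psi$. Moser's argument, with
parameters, deforms any family of markings to a family with $j^*\tau=\omega_F$,
and it fixes those which already have this property. We use such markings
whenever we form sums.

A positive form need not be symplectic. If $\beta$ is a $2$--form on $S^2$, then
\begin{equation}\label{square}
(\tau+f^*\beta)^2=\tau^2+2\,\tau\wedge f^*\beta,
\end{equation}
and $f^*\beta$ vanishes at the critical points. So if $\beta\ge0$ and
$\int\beta=s$, then $\tau+f^*\beta$ defines a block $\bX[s]$ of surplus $\nu-s$.
By convexity its equivalence class does not depend on $\beta$. If $\beta>0$
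everywhere, then $\tau+f^*\beta$ is symplectic.

\begin{defn}
Let $\nu(\bX)>2$. The symplectic manifold $\bX_\can$ is $(X,\tau+f^*\beta)$,
where $\beta>0$ and $\int\beta=\nu(\bX)-2$. Its symplectic class is $K$.
\end{defn}

\begin{lem}\label{Moser}
Up to symplectomorphism, $\bX_\can$ depends only on the equivalence class of
$\bX$. If $s\ge0$ and $\nu(\bX)-s>2$, then $\bX[s]_\can\cong\bX_\can$.
\end{lem}

\begin{proof}
The admissible $\beta$ form a convex set. A path of blocks or of forms $\beta$
gives a smooth family of closed symplectic manifolds. After the family is
trivialized, the symplectic class $K$ is constant, and Moser's theorem applies.
The second statement is a special case of the independence of $\beta$.
\end{proof}

Suppose that $f\colon X\to\PP^1$ is holomorphic and that $e-\nu\vp$ is a K\"ahler
class. The K\"ahler forms in this class are positive and form a convex set. So
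they define, together with a marking, a single equivalence class of blocks. We
call these \emph{K\"ahler blocks}. Since $f^*\beta$ is a semipositive
$(1,1)$--form, a K\"ahler block with $\nu>2$ has $\bX_\can$ equal to $X$ with its
canonical form.

We allow equality in (iii) so that blocks can be pulled back by maps which
collapse part of the base.

\begin{lem}\label{pull}
Let $h\colon S^2\to S^2$ be a smooth map of degree $N\ge1$ with nonnegative
Jacobian. Assume that the critical values of $f$ are regular values of $h$. Then
the pulled back fibration and form define a block $h^*\bX$ of surplus
$N\nu(\bX)$, marked over any preimage of the marked value.
\end{lem}

\begin{proof}
Near the critical points, the map $\tilde h\colon h^*X\to X$ is an
orientation-preserving local diffeomorphism, and we pull back the charts.
Elsewhere it is locally the product of $h$ with the identity of the fiber, so its
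Jacobian is nonnegative. This gives (i)--(iii). Finally, $\tilde h^*e=e$ and
$\tilde h^*\vp=N\vp$.
\end{proof}

\section{Fiber sums and the area defect}\label{Sums}

We now give a version of the symplectic sum \cite{G1} which keeps track of the
canonical class. Choose a rotationally symmetric map $k\colon D^2\to S^2$ which
is an orientation-preserving diffeomorphism from the interior of $D^2$ onto
$S^2\setminus\{\infty\}$, and which remains smooth when it is extended by the
constant $\infty$.

Let $\bX_1,\dots,\bX_N$ be blocks, with surpluses $\nu_i$ and with marked fibers
over the points $y_i$. Choose disjoint, positively parametrized closed disks
$E_1,\dots,E_N\subset S^2$, and let $\Sigma$ be the closure of their complement.
Define $h_i\colon S^2\to S^2$ to be the constant $y_i$ outside $E_i$. On $E_i$
let it be $k$ followed by an orientation-preserving diffeomorphism taking
$\infty$ to $y_i$. These choices form a connected space.

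Over the complement of $E_i$, the marking identifies $Y_i=h_i^*X_i$ with a
product, and the pulled back form $\tau_i$ is $\omega_F$. We may therefore glue
the restrictions $Y_i|_{E_i}$ to $F\times\Sigma$. The result is the fiber sum
$f\colon X\to S^2$, with a positive form $\tau$ equal to $\tau_i$ over $E_i$ and
to $\omega_F$ over $\Sigma$.

The class of $\tau$ need not be a combination of $e$ and $\vp$. To correct it,
choose disjoint collars $A_i\subset\Sigma$ of the circles $\partial E_i$. Choose
functions $\chi_i$ on $S^2$ which equal $1$ near $E_i$ and are supported in the
interior of $E_i\cup A_i$, and regard them also as functions on $X$. For closed
$1$--forms $\xi_1,\dots,\xi_N$ on $F$, set
\[ \tau_\xi=\tau+\sum_i d\chi_i\wedge\xi_i . \]

\begin{lem}\label{defect}
Each $\tau_\xi$ is positive. The $\xi_i$ can be chosen so that
\begin{equation}\label{class}
[\tau_\xi]=e-(\nu_1+\dots+\nu_N)\vp .
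\end{equation}
\end{lem}

\begin{proof}
The form $\tau_\xi$ is closed, and it differs from $\tau$ only over the collars.
Over $A_i$ it is $\omega_F+d\chi_i\wedge\xi_i$, which restricts to $\omega_F$ on
the fibers and has square zero. So it is positive.

Fix a unitary connection on $T^*F$ with Chern form $\omega_F$. The vertical
cotangent bundle of $Y_i$ extends over the critical points as a complex line
bundle. Give it a connection which is pulled back from $F$ over the complement of
$E_i$, and let $\sigma_i$ be its Chern form. These connections glue, so the
$\sigma_i$ glue to a form $\sigma$ on $X$ which represents $e$.

Let $\beta_i$ be a $2$--form supported in the interior of $E_i$, with integral
$\nu_i$. By Lemma~\ref{pull} there is a $1$--form $\eta_i$ on $Y_i$ with
\begin{equation}\label{eta}
\tau_i-\sigma_i+f^*\beta_i=d\eta_i .
\end{equation}
The left side vanishes over the disk $S^2\setminus\operatorname{int}E_i$, so
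$\eta_i$ is closed there. After subtracting an exact form from $\eta_i$, we may
assume that over this disk it is the pullback of a closed form $\xi_i$ on $F$.
Now $\chi_i\eta_i$ extends by zero to $X$, and
$d(\chi_i\eta_i)=\chi_i\,d\eta_i+d\chi_i\wedge\xi_i$. Summing over $i$,
\[ \tau_\xi-\sigma+\sum_i f^*\beta_i=d\Big(\sum_i\chi_i\eta_i\Big), \]
which is \eqref{class}.
\end{proof}

We call $\lambda_i=[\xi_i]\in H^1(F)$ the \emph{area defect} of $\bX_i$, relative
to the fixed connection. It is well defined modulo the image of $H^1(X_i)$. If a
loop $\gamma\subset F$ bounds a chain in $Y_i$, then $\lambda_i(\gamma)$ is the
integral over this chain of the left side of \eqref{eta}. So it measures the
failure of area to agree with the Chern form, much as the defect of \cite{FS}
measures the failure of the Lagrangian framing to be nullhomologous. A similar
normalization of surface diffeomorphisms is used by Seidel \cite{Se}.

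\begin{defn}
The \emph{sum} $\bX_1\#\cdots\#\bX_N$ is the block given by any $\tau_\xi$
satisfying \eqref{class}. It is marked by a fiber over
$\Sigma\setminus\bigcup A_i$.
\end{defn}

\begin{prop}\label{sum}
The equivalence class of a sum depends only on the equivalence classes of the
summands. Up to equivalence the operation is commutative and associative, and
\[ \bX[s]\#\bY\sim(\bX\#\bY)[s],\qquad \bX\psi\,\#\,\bY\psi\sim(\bX\#\bY)\psi \]
for all $s\ge0$ and $\psi\in\Mod(F)$.
\end{prop}

\begin{proof}
The solutions $\xi$ of \eqref{class} form an affine space, so they all give
equivalent blocks. Suppose that the summands or the auxiliary choices vary in a
smooth family. Then the primitives in \eqref{eta} can be chosen smoothly, for
instance by Hodge theory, and hence so can the $\xi_i$. We obtain a family of
blocks, which proves the first statement. Commutativity follows because the disks
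$E_i$ can be moved around one another.

An iterated sum is a simultaneous sum with one extra collar, which surrounds the
disks of the inner sum. If the inner sum is formed as in the proof of
Lemma~\ref{defect}, its primitive $\sum\chi_i\eta_i$ vanishes near its marked
fiber. So the correction in the extra collar may be taken to be zero. This gives
associativity.

Replacing $\bX$ by $\bX[s]$ adds to $\tau_\xi$ the pullback of a nonnegative form
of integral $s$, and the same $\xi$ still satisfies \eqref{class}. This gives the
first formula. For the second, represent $\psi$ by an area-preserving map. Then
$\psi\times\mathrm{id}$ on $F\times\Sigma$ and the identity over the $E_i$
identify the two sums.
\end{proof}

\section{Tori with vanishing cycles}\label{VC}

Consider a sum $\bX\#\bY$ of surplus greater than $2$. Let $\delta$ be a core
circle of the annulus $\Sigma$ which misses the collars. Near $F\times\delta$ the
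symplectic form is $\omega_F+f^*\beta$, so $T_\gamma=\gamma\times\delta$ is a
Lagrangian torus for each embedded loop $\gamma\subset F$. Changing the marking
of one summand by a Dehn twist about $\gamma$ changes the underlying manifold by
$\pm1$ surgery on $T_\gamma$ in the Lagrangian framing \cite{ADK,FS}. This may
alter the area defect, but the sum of blocks compensates for the change. We now
show that the compensated surgery is trivial when $\gamma$ is a vanishing cycle
of one summand.

Let $G(\bX)\subset\Mod(F)$ be the group generated by the Dehn twists about the
vanishing cycles of all the critical points of $\bX$. Here the cycles are carried
to the marked fiber along arbitrary paths of regular values. When a fiber
contains several critical points, $G(\bX)$ can be larger than the monodromy
group. This happens for $abc$--surfaces.

\begin{prop}\label{twist}
If $\psi\in G(\bX)$, then $\bX\psi\sim\bX$.
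\end{prop}

\begin{proof}
We first separate the critical values. In the charts about a critical point,
replace $f$ by $f_t=f+t\rho$. Here $\rho$ is a compactly supported bump function
equal to $1$ near the critical point, and $t$ is a small complex number. Near the
critical point the fibers are unchanged. The support of $d\rho$ is a compact set
of regular points, so for small $t$ no new critical points appear and condition
(i) of Definition~\ref{block} persists. The form $\tau$ and the classes $e$ and
$\vp$ do not change. Thus we have a family of blocks.

Doing this at each critical point, we may assume that each fiber contains at most
one. Every generator of $G(\bX)$ is now the monodromy around a loop of regular
values, and hence so is $\psi$. Transporting the marking around such a loop gives
a family of blocks from $\bX$ to $\bX\psi$.
\end{proof}

\begin{thm}\label{trivial}
Let $\nu(\bX)+\nu(\bY)>2$ and let $\psi\in G(\bX)$. Then $(\bX\#\bY\psi)_\can$ is
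symplectomorphic to $(\bX\#\bY)_\can$.
\end{thm}

\begin{proof}
By Propositions~\ref{twist} and \ref{sum},
$\bX\#\bY\psi\sim\bX\psi\,\#\,\bY\psi\sim(\bX\#\bY)\psi$. Now apply
Lemma~\ref{Moser}, noting that the marking plays no part in the definition of the
symplectic form.
\end{proof}

The smooth counterpart of this theorem is a lemma of Auroux which is used in
\cite{CW}. What is gained here is that every form in the argument lies in the
class $K$.

\section{Holomorphic fiber sums}\label{Hol}

It is a familiar principle that smoothing a normal crossing produces a symplectic
sum. We need this up to symplectomorphism, in the canonical class, and so we give
a proof.

Let $(u,v)$ be affine coordinates on $\PP^1\times\PP^1$. Put $B_1=\{v=0\}$ and
$B_2=\{u=0\}$, and for $\ve>0$ let $B_\ve$ be the closure of $\{uv=\ve\}$. Let
$H_1$ and $H_2$ be the pullbacks of the point classes of the two factors. Let $U$
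be a neighborhood of $B_1\cup B_2$, and let $\pi\colon\cX\to U$ be a proper
holomorphic map from a complex $3$--fold. Assume that
\begin{enumerate}
\item[(a)] the origin is a regular value, with fiber $F$;
\item[(b)] $\pi$ is transverse to $B_i$, and $X_i=\pi^{-1}(B_i)\to B_i$ is a
Lefschetz fibration, for $i=1,2$;
\item[(c)] $\cX$ has a K\"ahler form $\Omega$ in the class
$c_1(K_{\cX/U})-\nu_1\pi^*H_1-\nu_2\pi^*H_2$, where $\nu_1+\nu_2>2$.
\end{enumerate}
Then $X_i$ is a K\"ahler block $\bX_i$ of surplus $\nu_i$. We give the two blocks
the same marking, onto the fiber over the origin.

\begin{prop}\label{smoothing}
For small $\ve>0$, the surface $X_\ve=\pi^{-1}(B_\ve)$ is smooth and has ample
canonical class. With its canonical form it is symplectomorphic to
$(\bX_1\#\bX_2)_\can$.
\end{prop}

\begin{proof}
For a smooth map $m\colon S^2\to U$ transverse to $\pi$, set
\[ X_m=\{(y,p)\in S^2\times\cX \mid m(y)=\pi(p)\}. \]
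Fix an area form $\beta$ on $S^2$ of integral $\nu_1+\nu_2-2$, and give
$S^2\times\cX$ the symplectic form $\beta+\Omega$. We shall realize both
manifolds as symplectic submanifolds of the form $X_m$.

Use cylindrical coordinates $(r,\theta)\in\R\times S^1$ on $S^2$. Let $\kappa(r)$
be a smooth odd function which vanishes on $[-1,1]$, has positive derivative
outside this interval, and equals $\exp(r)$ for $r\ge2$. Define
\[ m_0(r,\theta)=\big(\max(\kappa,0)\exp(i\theta),\
                      \max(-\kappa,0)\exp(-i\theta)\big). \]
This is a smooth map transverse to $\pi$. It collapses the annulus $|r|\le1$ to
the origin, and on the two remaining disks it is a map of the kind used in
Section~\ref{Sums}. So $X_{m_0}$ is the fiber sum constructed there, and $\Omega$
restricts to $\tau$. Away from the critical points, $K_{\cX/U}$ pulls back to the
vertical cotangent bundle. Hence (c) gives $[\tau]=e-(\nu_1+\nu_2)\vp$, and we
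may take $\xi=0$. It follows that
\[ (X_{m_0},\beta+\Omega)=(\bX_1\#\bX_2)_\can . \]

Next choose a compactly supported function $\ell(r)$ with $\ell'>0$ on $[-1,1]$.
For small $\ve>0$ the function $\kappa_\ve=\kappa+\ve\ell$ has positive
derivative everywhere. Put
\[ m_\ve(r,\theta)=\big(R_+\exp(i\theta),\ R_-\exp(-i\theta)\big),\qquad
   R_\pm=\tfrac12\Big(\sqrt{\kappa_\ve^2+4\ve}\pm\kappa_\ve\Big). \]
Since $R_+R_-=\ve$, this is an orientation-preserving diffeomorphism of $S^2$
onto $B_\ve$. We claim that $m_\ve\to m_0$ in $C^1$ as $\ve\to0$. Uniform
convergence is clear, and so is smooth convergence outside any neighborhood of
the annulus $|r|\le1$. Near the annulus we have $|R_\pm'|\le|\kappa_\ve'|$, and
$\kappa'$ vanishes on the annulus. The claim follows.

Transversality to $\pi$ is a $C^1$--open condition on $m$, and the submanifold
$X_m$ varies continuously with $m$ in the $C^1$ topology. So $X_m$ is a
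symplectic submanifold for all smooth $m$ in a path-connected
$C^1$--neighborhood of $m_0$. For small $\ve$, join $m_0$ to $m_\ve$ by a smooth
path in this neighborhood. This gives an isotopy of symplectic submanifolds of
$S^2\times\cX$. By Moser's theorem, $X_{m_0}$ and $X_{m_\ve}$ are
symplectomorphic.

Finally, projection to $\cX$ identifies $X_{m_\ve}$ with $X_\ve$. The form
becomes the sum of $\Omega$ and the pullback of an area form on $B_\ve$, so it is
K\"ahler. Since $H_i\cdot B_\ve=1$, its class is $c_1(K_{\cX/U})-2\vp$. By
adjunction this is the canonical class of $X_\ve$, which is therefore ample.
\end{proof}

\section{Symplectomorphic surfaces which are not deformation equivalent}
\label{ABC}

Fix $b\ge2$. We now allow one of $a$ and $c$ to be zero. The surface $S(a,b,c)$
is a finite cover of $\PP^1\times\PP^1$. Its canonical class is the pullback of
$\cO(a+c-2,2b-2)$, which is ample when $a+c\ge3$. The surfaces with given
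$a,b,c$ form a connected family, so for $a+c\ge3$ they are all canonically
symplectomorphic.

We fiber $S(a,b,c)$ over $\PP^1$ by the coordinate $t$. The class $e-\nu\vp$ is
K\"ahler for $\nu<a+c$. A regular fiber has genus $4b-3$. It is a
$(\mathbf{Z}/2)^2$--cover of the $x$--line, branched at the $2b$ roots of
$P_t=P(t,\cdot)$, which we color red, and the $2b$ roots of $Q_t$, which we color
blue.

Consider an embedded arc in the $x$--line which joins two branch points and meets
no others. Its preimage is a pair of circles if the endpoints have the same
color, and a single circle otherwise. We call all such circles \emph{arc cycles}.

Let $p(x)$ be a real polynomial of degree $2b$ with distinct positive roots, and
take as reference fiber
\[ F\colon\qquad z^2=p(x),\qquad w^2=p(-x). \]
The involution $x\mapsto-x$ exchanges the colors, and it has the four lifts
\begin{equation}\label{Psi}
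\Psi(x,z,w)=(-x,\pm w,\pm z).
\end{equation}
The following statement about $\Mod(F)$ is the main step in the proof of
diffeomorphism in \cite{CW}.

\begin{thm}[Catanese--Wajnryb]\label{CWthm}
One of the lifts \eqref{Psi} is isotopic to a product of Dehn twists about arc
cycles and their inverses.
\end{thm}

From now on $\Psi$ denotes this lift.

Let $V$ be the space of binary forms of degree $2b$. Let $\Delta\subset V\times V$
be the hypersurface of pairs whose product has a multiple root. It has three
components, according to the colors of the roots which collide. Call $(P,Q)$
\emph{general} if the curve $t\mapsto(P_t,Q_t)$ meets $\Delta$ transversely, and
only at pairs whose product has one double root and no other multiple root.

For a general pair the surface is smooth and $t$ is a Lefschetz fibration.
Indeed, where two red roots collide, the local model is two copies of
$z^2=x^2-t$, and similarly for blue roots. Where a red root meets a blue root, it
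is $z^2=x$, $w^2=x-t$, that is, $t=z^2-w^2$. In each case the vanishing cycles
are precisely the arc cycles over the short arc between the colliding roots.

We shall always require $(P_0,Q_0)=(p(x),p(-x))$, and we mark each surface by the
inclusion of $F$. General pairs are dense among those satisfying this condition.
This follows from Sard's theorem, because the value at any $t\ne0$ can be varied
freely. (If $a=0$, then $P_t=p$ for all $t$, and the same argument applies in
$\{p\}\times V$.)

\begin{lem}\label{arcs}
If $a,c\ge1$, there is a general pair for which every arc cycle is a vanishing
cycle of $S(a,b,c)$. Hence $\Psi\in G(\bX)$ for the associated K\"ahler blocks
$\bX$.
\end{lem}

\begin{proof}
Put $W=(V\times V)\setminus\Delta$. A generic affine line $L$ through $(P_0,Q_0)$
meets each component of $\Delta$ transversely. By Zariski's theorem,
$\pi_1(L\cap W)\to\pi_1(W)$ is onto. Regard a parametrization of $L$ as a pair
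$(P,Q)$ of degrees at most $2a$ and $2c$ in $t$, and perturb it slightly to a
general pair. A finite set of loops generating $\pi_1(W)$ persists, and so do the
intersections with the three components of $\Delta$. Thus every element of
$\pi_1(W)$ comes from a loop of regular values, and each of the three kinds of
collision occurs.

The space $W$ fibers, with connected fiber, over the space of configurations of
$2b$ red and $2b$ blue points in $\PP^1$. So every color-preserving mapping class
of the marked sphere is the monodromy of a loop of regular values. These mapping
classes act transitively on the arcs whose endpoints have given colors. Every arc
is therefore contracted along some path to a critical value.
\end{proof}

\begin{lem}\label{add}
Let $X_i=S(a_i,b,c_i)$, $i=1,2$, be given by general pairs $(P^{(i)},Q^{(i)})$.
Let $\bX_i$ be the K\"ahler blocks of rational surplus $\nu_i<a_i+c_i$, and
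assume that $\nu_1+\nu_2>2$. Then $(\bX_1\#\bX_2)_\can$ is symplectomorphic to
$S(a_1+a_2,b,c_1+c_2)$ with its canonical form.
\end{lem}

\begin{proof}
Set
\[ P=P^{(1)}(u,x)+P^{(2)}(v,x)-p(x),\qquad Q=Q^{(1)}(u,x)+Q^{(2)}(v,x)-p(-x). \]
These are sections of $\cO(2a_1,2a_2,2b)$ and $\cO(2c_1,2c_2,2b)$ on
$(\PP^1)^3$. Let $\cX$ be the cover $z^2=P$, $w^2=Q$, and let $\pi=(u,v)$. The
divisors $v=0$ and $u=0$ in $\cX$ are the smooth surfaces $X_1$ and $X_2$. So
$\cX$ is smooth near them, and conditions (a) and (b) of Section~\ref{Hol} hold
over a neighborhood $U$ of the axes.

The class in (c) is the pullback of
\[ (a_1+c_1-\nu_1,\ a_2+c_2-\nu_2,\ 2b-2) \]
under a finite map. It is therefore ample, and (c) holds. On $B_\ve$ the sections
$P$ and $Q$ have degrees $2(a_1+a_2)$ and $2(c_1+c_2)$. Since $X_\ve$ is smooth,
its branch curves are smooth and transverse. Thus $X_\ve=S(a_1+a_2,b,c_1+c_2)$,
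and Proposition~\ref{smoothing} gives the result.
\end{proof}

\begin{thm}\label{step}
If $a\ge1$ and $b,c\ge2$, then $S(a,b,c)$ and $S(a+1,b,c-1)$ are canonically
symplectomorphic.
\end{thm}

\begin{proof}
Let $\bX$ be the K\"ahler block of surplus $a+c-\frac54$ on the surface
$S(a,b,c-1)$ given by Lemma~\ref{arcs}. Choose $q(t,x)$ of bidegree $(2,2b)$ with
$q(0,x)=p(-x)$, so that the pair $(p,q)$ is general. Consider the surfaces
\begin{align*}
Y=S(0,b,1)&\colon\quad z^2=p(x),\quad w^2=q(t,x),\\
Y'=S(1,b,0)&\colon\quad z^2=q(t,-x),\quad w^2=p(-x).
\end{align*}
Both have fiber $F$ over $t=0$. Let $\bY$ and $\bY'$ be their K\"ahler blocks of
surplus $\frac34$. The total surplus of either sum with $\bX$ is
$a+c-\frac12>2$. So Lemma~\ref{add} gives symplectomorphisms
\[ S(a,b,c)\cong(\bX\#\bY)_\can,\qquad S(a+1,b,c-1)\cong(\bX\#\bY')_\can . \]
Formula \eqref{Psi}, applied for every $t$, defines a fiber-preserving
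biholomorphism $Y\to Y'$ which restricts to $\Psi$ on $F$. Hence
$\bY'\sim\bY\Psi^{-1}$. Since $\Psi^{-1}\in G(\bX)$, the result follows from
Theorem~\ref{trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Theorem~\ref{step}, the symplectomorphism type of $S(a,b,c)$ depends only on
$r=a+c-2$ and $s=2b-2$. The direct image of the structure sheaf on
$\PP^1\times\PP^1$ is
\[ \cO\oplus\cO(-a,-b)\oplus\cO(-c,-b)\oplus\cO(-a-c,-2b). \]
It follows that
\[ K^2=8rs,\qquad \chi(\cO)=\tfrac32\,rs+r+s+2. \]
So the Chern numbers determine the unordered pair $\{r,s\}$.

Suppose that $S(a',b',c')$ has the same Chern numbers but $(r',s')=(s,r)$. Then
$a+c=2b'$ and $a'+c'=2b$. The two surfaces are therefore canonically
symplectomorphic to $S(b',b,b')$ and $S(b,b',b)$ respectively, and these are
identified by exchanging the factors of $\PP^1\times\PP^1$. Conversely, Chern
numbers are symplectic invariants. This proves (a).

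The surfaces $S(a,b,c)$ with $a,c\ge1$ are simply connected \cite{C1}. It is
proved in \cite{CW} that for every $h$ there are $h$ of them, in our range and
with the same values of $b$ and $a+c$, no two of which are deformation
equivalent. Together with (a), this proves (b).
\end{proof}

\section{Fibrations which become symplectomorphic after base change}\label{BC}

The surfaces of the last section differ only in the gluing of two summands. We
next treat arbitrary isomorphisms of Lefschetz fibrations. These require extra
area in the base, which we shall borrow from the other summands of a long sum.

A marked Lefschetz fibration with one critical point on each singular fiber
determines a factorization of the identity of $\Mod(F)$ into Dehn twists, up to
Hurwitz equivalence. We denote this equivalence by $\approx$. The factorization
of a sum is the concatenation of those of the summands. The first lemma is the
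usual argument of Thurston and Gompf \cite{Th,G2}.

\begin{lem}\label{Thurston}
If two blocks $\bX$ and $\bX'$ have the same surplus and Hurwitz equivalent
factorizations, then $\bX[s]\sim\bX'[s]$ for all large $s$.
\end{lem}

\begin{proof}
The marked fibrations are isomorphic \cite{Kas,Mat}. Both are assembled from the
same local models, so the isomorphism may be taken to be holomorphic near the
critical points. Identify them, and put $\tau_t=(1-t)\tau+t\tau'$. These forms
are cohomologous, and they satisfy (i) and (ii) of Definition~\ref{block}. By
(ii), $\tau_t^2>0$ on a fixed neighborhood of the critical points. Let $\beta$ be
an area form of integral $1$. By (i), $\tau_t\wedge f^*\beta$ is uniformly
positive outside that neighborhood. So by \eqref{square}, the forms
$\tau_t+sf^*\beta$ are all positive when $s$ is large.
\end{proof}

Write $\bX^N$ for the sum of $N$ copies of $\bX$.

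\begin{lem}\label{power}
Let $\bX$ be a K\"ahler block. Let $h\colon\PP^1\to\PP^1$ be holomorphic of
degree $N$ and unramified over the critical values of $f$. If $N\nu(\bX)>2$, then
$h^*X$ has ample canonical class, and with its canonical form it is
symplectomorphic to $(\bX^N)_\can$.
\end{lem}

\begin{proof}
The form on $h^*\bX$ is a semipositive $(1,1)$--form. It is positive on the
fibers and at the critical points. So the form on $(h^*\bX)_\can$ is K\"ahler,
and it lies in the canonical class.

Choose a closed disk $D$ which contains the branch values of $h$ in its interior
and contains no critical value of $f$. Identify the base with $S^2$ so that $D$
is round. There is a radial homotopy $k_t$, with $k_0=\mathrm{id}$ and
$k_t(D)\subset D$, such that $k_t$ is a diffeomorphism for $t<1$, while $k_1$
collapses $D$ to its center and is a diffeomorphism on the complement of $D$.
Lemma~\ref{pull} applies to each $k_t\circ h$. So, with suitable markings,
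$h^*\bX\sim(k_1\circ h)^*\bX$.

The preimage under $h$ of the complement of $D$ consists of $N$ disks, each
mapped diffeomorphically, and $k_1\circ h$ is constant outside them. Thus
$(k_1\circ h)^*\bX$ is a sum of $N$ identically marked copies of $\bX$, with
$\xi=0$. By Proposition~\ref{sum}, the choice of the common marking is
immaterial. Now apply Lemma~\ref{Moser}.
\end{proof}

We shall use Auroux's stable classification \cite[Theorem~1.1]{A1} in the
following form. For each $g\ge3$ there is a genus $g$ Lefschetz fibration $f_g^0$
with irreducible fibers and with this property. Suppose that two genus $g$
Lefschetz fibrations over $S^2$ have irreducible fibers, the same Euler number,
the same signature, and sections of the same self-intersection. Then they become
isomorphic after fiber sum with sufficiently many copies of $f_g^0$.

\begin{thm}\label{T2}
Let $f\colon X\to\PP^1$ and $f'\colon X'\to\PP^1$ be holomorphic Lefschetz
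fibrations of genus $g\ge3$ whose singular fibers are irreducible with one node.
Assume that
\begin{enumerate}
\item[(a)] both monodromy groups are all of $\Mod(F)$;
\item[(b)] $X$ and $X'$ have the same Chern numbers;
\item[(c)] $f$ and $f'$ have sections of the same self-intersection.
\end{enumerate}
Then there is an $N_0$ with the following property. Let $h$ and $h'$ be
holomorphic self-maps of $\PP^1$ of the same degree $N\ge N_0$, unramified over
the critical values of $f$ and $f'$ respectively. Then $h^*X$ and $h'^*X'$ are
canonically symplectomorphic.
\end{thm}

\begin{proof}
By Arakelov's theorem \cite{Ar}, a non-isotrivial family of stable curves over a
complete curve has ample relative canonical class. So $X$ and $X'$ carry K\"ahler
blocks $\bX$ and $\bX'$ with the same surplus $\nu>0$. Let $W$ and $W'$ be their
factorizations.

Recall that a factorization of the identity is Hurwitz equivalent to its
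conjugate by any element of the group which its factors generate. By (a), $W$ and
$W'$ are therefore equivalent to all their conjugates. Hence Auroux's theorem
gives $WZ\approx W'Z$, where $Z=t_1\cdots t_m$ is a word in Dehn twists about
nonseparating curves.

Such twists are all conjugate, so for each $i$ we have $W\approx t_iW_i$ for some
word $W_i$. Moving the $t_i$ to the left by Hurwitz moves, we get
$W^m\approx ZR$ for some word $R$. Consequently
\[ W^{m+1}\approx WZR\approx W'ZR\approx W'W^m . \]
In the same way $(W')^{m+1}\approx W(W')^m$. By Lemma~\ref{Thurston} there is an
$s$ such that
\[ \bX^{m+1}[s]\sim(\bX'\#\bX^m)[s],\qquad
   (\bX')^{m+1}[s]\sim(\bX\#(\bX')^m)[s]. \]

By Proposition~\ref{sum}, these relations may be applied to any $m+1$ summands of
a longer sum, and the same area $s$ serves each time. Let $N\ge2m$. Applying the
first relation $N-m$ times and the second $m$ times gives
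\[ \bX^N[s]\sim\big(\bX^m\#(\bX')^{N-m}\big)[s]\sim(\bX')^N[s]. \]
If also $N\nu-s>2$, then Lemma~\ref{Moser} shows that
$(\bX^N)_\can\cong((\bX')^N)_\can$. Lemma~\ref{power} completes the proof.
\end{proof}

For an example, take a generic pencil of curves of bidegree $(5,6)$ on
$\PP^1\times\PP^1$. Take also a generic pencil in the class $8H-2E$ on the blowup
$\mathbf{F}_1$ of the plane. Both have genus $20$, irreducible members and $60$
base points. The adjoint classes $(3,4)$ and $5H-E$ are ample and primitive, so
both monodromy groups are all of $\Mod(F)$ by the theorem of Cr\'etois and Lang
\cite{CL}. Thus for large $N$, the smooth hypersurfaces of tridegree $(5,6,N)$ in
$(\PP^1)^3$ are canonically symplectomorphic to those of class $(8H-2E,N)$ in
$\mathbf{F}_1\times\PP^1$.

\section{Discussion}

Theorem~\ref{T1} does not conflict with \cite{CLW}, since our symplectomorphisms
need not respect the maps to $\PP^1\times\PP^1$. It shows that the braid
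monodromy studied there is not an invariant of the canonical form.

Auroux \cite{A2} asked whether integral symplectic $4$--manifolds with the same
values of $c_1^2$, $c_2$, $c_1\cdot[\omega]$ and $[\omega]^2$ are always related
by Luttinger surgeries. This is false in general, by work of Iida \cite{I} and of
Dai, Hao and Ning \cite{DHN}. Theorems~\ref{T1} and \ref{T2} describe classes of
minimal surfaces of general type in which no surgery is needed at all. We have no
effective bound for $N_0$ in Theorem~\ref{T2}, and we have not determined when
the surfaces in that theorem are deformation equivalent.

Two questions remain. The first is whether isomorphic holomorphic Lefschetz
fibrations with ample canonical class are always canonically symplectomorphic,
with no base change. Our argument proves this only when the isomorphism is a
regluing by vanishing cycles, or when there is enough surplus to pay for
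Lemma~\ref{Thurston}. The second concerns the homeomorphic Horikawa surfaces.
Their genus $2$ fibrations have different monodromy groups, whereas the regluings
of Theorem~\ref{trivial} preserve the group $G$. A different decomposition would
be needed to treat them by this method.

\end{document}
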